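\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BK}{\mathbb K}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CT}{\mathcal T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\p}{\mathfrak p}
\newcommand{\sS}{\mathsf S}
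\newcommand{\bs}{\backslash}
\newcommand{\tw}{{}^\sigma}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetric square $L$-functions]{On the Blasius-Deligne conjecture for the symmetric square $L$-functions of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real field. We prove the Galois equivariant period relations predicted by Deligne and Blasius for all critical values of the twisted symmetric square $L$-functions of $\Pi$. The result is unconditional if $n$ is odd, or if the two middle entries of the weight differ at every real place. Otherwise it requires one nonzero twisted central value of the standard $L$-function; without this we still prove that the ratios of quadratic twists are algebraic. The case $n=2$ is due to J. Sturm and J. Im.
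\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Deligne and Blasius (\cite{D79,B97}) predict how a critical value of an $L$-function changes when the critical point is moved or a character twist is made. In this paper we study this prediction for the symmetric square $L$-functions of $\GL_n$ over totally real fields. No self-duality is assumed, and the ramification is arbitrary.

Let $F$ be a totally real field of degree $r$, with adele ring $\BA=F_\infty\times\BA_f$. We write $v$ for a real place and $\p$ for a finite place. Let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\BA)$, $n\geq2$, which is regular algebraic (\cite{Cl90}). Thus each $\Pi_v$ has nonzero relative Lie algebra cohomology with coefficients in $M_{\mu^v}^\vee$, where $M_{\mu^v}$ is the irreducible algebraic representation of highest weight $\mu^v=(\mu^v_1\geq\dots\geq\mu^v_n)$. There is an integer $w$ such that
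\[
\mu_i^v+\mu^v_{n+1-i}=w\qquad\text{for all $v$ and $i$},
\]
and $\Pi\otimes|\det|^{-w/2}$ is unitary and tempered at infinity. For $\sigma\in\Aut(\BC)$, Clozel's conjugate $\tw\Pi$ is again regular algebraic and cuspidal, with weight $\mu^v$ at the place $\sigma\circ v$. Put
\[
g:=1+\min_{v,i}\,(\mu_i^v-\mu^v_{i+1}),\qquad d_+:=\Big\lfloor\frac{(n+1)^2}4\Big\rfloor,\qquad d_-:=\Big\lfloor\frac{n^2}4\Big\rfloor,
\]
so that $d_++d_-=n(n+1)/2$.

For a Hecke character $\eta$ of $F$ of finite order, let $\oL(s,\Pi,\Sym^2\otimes\eta)$ be the Euler product over all \emph{finite} places, with factors given by the local Langlands correspondence. The same convention applies to the other $L$-functions below. Let $\CG(\eta)$ be the Gauss sum of $\eta$ (see \eqref{gauss}).

\begin{dfn}\label{def:crit}
A pair $(m,\eta)$ with $m\in\BZ$ is \emph{critical of sign $+$} if
\[
1\leq m+w\leq g\quad\text{and}\quad \eta_v(-1)=(-1)^{m+n+1}\ \text{ for all }v,
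\]
and \emph{critical of sign $-$} if
\[
1-g\leq m+w\leq 0\quad\text{and}\quad \eta_v(-1)=(-1)^{m+n}\ \text{ for all }v.
\]
\end{dfn}

\begin{rem}\label{rem:crit}
These are exactly the critical points in the sense of Deligne. Indeed, the symmetric square of the parameter of $\Pi_v\otimes|\det|^{-w/2}$ is the sum of $\lceil n/2\rceil$ copies of $\mathrm{sgn}^{w+n+1}$ and of representations induced from characters $(z/\bar z)^a$ of $\BC^\times$. The exponents $a$ are positive integers, the least of which is $1+\min_i(\mu^v_i-\mu^v_{i+1})$. Since every algebraic Hecke character of $F$ has the form $\eta|\cdot|^m$, all algebraic twists are covered.
\end{rem}

\begin{cond}\label{cond}
One of the following holds.
\begin{itemize}
\item[(a)] $n$ is odd.
\item[(b)] $n$ is even and $\mu^v_{n/2}>\mu^v_{n/2+1}$ for all $v$. This is automatic if $w$ is odd.
\item[(c)] $n$ is even and $\oL(\frac{1-w}2,\Pi\otimes\chi)\neq0$ for some Hecke character $\chi$ of finite order.
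\end{itemize}
\end{cond}

Our main result is the following.

\begin{thm}[Blasius-Deligne conjecture]\label{main}
Assume Condition \ref{cond}, and let $\Omega_\pm(\tw\Pi)\in\BC^\times$ be the periods of Definition \ref{def:period}. For every critical pair $(m,\eta)$ of sign $\pm$ and every $\sigma\in\Aut(\BC)$,
\begin{equation}\label{reci}
\sigma\left(\frac{\oL(m,\Pi,\Sym^2\otimes\eta)}{(2\pi\ri)^{mrd_\pm}\,\CG(\eta)^{d_\pm}\,\Omega_\pm(\Pi)}\right)
=\frac{\oL(m,\tw\Pi,\Sym^2\otimes\tw\eta)}{(2\pi\ri)^{mrd_\pm}\,\CG(\tw\eta)^{d_\pm}\,\Omega_\pm(\tw\Pi)}.
\end{equation}
In particular, the quotient in parentheses lies in the compositum $\BQ(\Pi,\eta)$ of the rationality fields of $\Pi$ and $\eta$.
\end{thm}

As in the other automorphic forms of the conjecture, no motive is assumed to exist, and the periods are not compared with motivic periods. The next statement is the case $m=1$. For self-dual $\Pi$ of symplectic type, it concerns the twisted adjoint $L$-values of $\mathrm{SO}_{2q+1}$.

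\begin{cor}
Suppose that $n=2q$, $w=0$, and Condition \ref{cond} holds. Then for every totally even $\eta$,
\[
\frac{\oL(1,\Pi,\Sym^2\otimes\eta)}{\CG(\eta)^{q(q+1)}\,\oL(1,\Pi,\Sym^2)}\in\BQ(\Pi,\eta).
\]
\end{cor}

Part (c) of Condition \ref{cond} is expected to hold for every $\Pi$ with $n$ even. It is known for $n=2$ (\cite{R89}), and for $n=4$ when $F=\BQ$ (\cite{RY23}). Thus over $\BQ$, Theorem \ref{main} is unconditional for all $n\leq5$. We are not able to remove Condition \ref{cond} in general. Without it we prove the following.

\begin{thm}\label{main2}
Let $\Pi$ be arbitrary, let $(m,\eta)$ be critical, and let $\eta_1$ be a totally even Hecke character whose order is a power of $2$. Put
\[
R:=\oL(m,\Pi,\Sym^2\otimes\eta\eta_1)\big/\oL(m,\Pi,\Sym^2\otimes\eta).
\]
If $\eta_1$ is quadratic, then $R^2\in\BQ(\Pi,\eta)^\times$. In general, $R$ is algebraic provided that the base change of $\Pi$ to the cyclic extension cut out by $\eta_1^2$ is cuspidal.
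\end{thm}

We now comment on earlier work.

\begin{rem}
For $n=2$, Theorem \ref{main} goes back to Sturm (\cite{St80,St89}) and Im (\cite{Im91}), who use holomorphic forms of half-integral weight. For $n\geq3$, the results known to us are of two kinds. Some treat special $\Pi$ for which the $L$-function factors, such as symmetric square lifts from $\GL_2$ (see \cite{PSS}). The others relate the single value at $s=1$ of an adjoint $L$-function to Whittaker periods or Petersson norms (\cite{GHL,BR17,CI23}). Note that $\oL(s,\Pi\times\Pi\otimes\eta)$ has no critical points, so results on critical values of Rankin-Selberg convolutions do not apply to it.
\end{rem}

\begin{rem}
Period relations of the shape \eqref{reci} are proved for $\GL_n\times\GL_{n-1}$ by Li, Liu and Sun (\cite{LLS24}), for $\GL_n\times\GL_n$ over fields containing a CM field by Jin, Li, Liu and Sun (\cite{JLLS}), and for standard $L$-functions of symplectic type by Jiang, Liu, Sun and Tian (\cite{JLST}). These papers obtain archimedean period relations from integrals over open orbits, combined with translation functors. The non-vanishing hypothesis for $\GL_n\times\GL_{n-1}$ is a theorem of Sun (\cite{S17}).
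\end{rem}

\begin{rem}
We use the zeta integrals of Flicker (\cite{F88}) and of Bump and Friedberg (\cite{BF90}). The corresponding modular symbols were studied by Ghate for $n=2$ (\cite{G99}) and by Mahnkopf for $n=3$ (\cite{M98}), respectively. For recent work on the local integrals see \cite{LS26,FA26,JLS26}. An application to standard $L$-functions is announced in \cite{JLS26}.
\end{rem}

We outline the proof. Let $E/F$ be a CM extension with quadratic character $\eta_E$. The twisted Asai $L$-function of the base change $\Pi_E$ is
\[
\oL(s,\Pi,\Sym^2\otimes\eta)\,\oL(s,\Pi,\wedge^2\otimes\eta\eta_E).
\]
Flicker's integral represents this product. The Bump-Friedberg integral represents its second factor times a standard $L$-value, which Condition \ref{cond} allows us to choose nonzero. Both integrals are cup products of a cuspidal class with an Eisenstein class.

The main difficulty is archimedean, and we treat it in the same way for both integrals. The Mellin transforms of a cohomological Whittaker form define a linear functional on the homology of a finite-dimensional complex $\CD$, which is defined algebraically. We prove that this homology has dimension at most one (Theorem \ref{thm:one}) and that the functional is nonzero (Theorem \ref{thm:NV}). Each critical point gives a cycle in $\CD$. An integral attached to an open orbit in a quotient of the unipotent group shows that this cycle is not a boundary (Theorem \ref{thm:open}). So the archimedean symbols at the different critical points are the values of one nonzero functional on a line, and this is what the period relations require.

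The paper is arranged as follows. Sections \ref{sec:D} and \ref{sec:open} study $\CD$ and its cycles. Sections \ref{sec:APR} and \ref{sec:NV} contain the archimedean period relations and the non-vanishing hypothesis, and Section \ref{sec:NAPR} treats the finite places. The global modular symbols are introduced in Section \ref{sec:MS}. Theorems \ref{main} and \ref{main2} are proved in Section \ref{sec:end}.

\section{Truncated Homology and Bruhat Complexes}\label{sec:D}

\subsection{The truncated complex}
Let $\BK$ be $\BR$ or $\BC$, let $e:=[\BK:\BR]$, and view $G:=\GL_n(\BK)$ as a real Lie group. Let $B$ be the upper triangular Borel subgroup, $\delta_B$ its modular character, and $N$ its unipotent radical. In Sections \ref{sec:D} to \ref{sec:NV}, gothic letters denote complexified Lie algebras. Fix a dominant $\mu\in\BZ^n$ with $\mu_i+\mu_{n+1-i}=w$, and let $M:=M_\mu^{\boxtimes e}$, a representation of $G_\BC=\GL_n(\BC)^e$. Fix $\tau\in\BK^\times$ and define a homomorphism
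\begin{equation}\label{psi0}
\psi_0:N\to\BR,\qquad u\mapsto \mathrm{Tr}_{\BK/\BR}\Big(\tau\sum_i u_{i,i+1}\Big).
\end{equation}
Let $A$ be the group of matrices $a=\diag(a_1,\dots,a_n)$ with $a_i>0$ and $a_n=1$. It has coordinates $x_i:=a_i/a_{i+1}$, $1\leq i\leq n-1$.

Put $C:=\wedge^\bullet\mathfrak n\otimes M$. If $A$ acts on $c\in C$ by a character $\gamma$, define $\kappa(c)\in(\frac12\BZ)^{n-1}$ by
\[
x^{\kappa(c)}=\delta_B(a)^{1/2}(\det a)^{ew/2}\gamma(a)^{-1},
\]
and put $|\kappa(c)|:=\sum_i\kappa_i(c)$. For $t\in\BC$, let $\partial_t$ be the differential on $C$ that computes $\oH_\bullet(\mathfrak n,M\otimes\exp(-t\psi_0))$. Then $\partial_t=\partial_0+t\partial'$, where $\partial_0$ preserves $\kappa$, and $\partial'$ is a sum of operators each of which raises one coordinate $\kappa_i$ by $1$. Hence
\[
\CD:=\mathrm{Span}\{c\mid\kappa_i(c)>0\text{ for all }i\}
\]
is a subcomplex for every $t$. For $t\neq0$, after choosing $t^{1/2}$, we have an isomorphism
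\begin{equation}\label{scale}
(\CD,\partial_1)\xrightarrow{\ \sim\ }(\CD,\partial_t),\qquad c\mapsto t^{|\kappa(c)|}c.
\end{equation}
Such truncations by weights are familiar from weighted cohomology (\cite{GHM}).

\begin{thm}\label{thm:one}
The total homology of $(\CD,\partial_1)$ has dimension at most one.
\end{thm}

We first prove a combinatorial statement.

\subsection{Bruhat complexes}
An \emph{alphabet} of size $n$ is a disjoint union $\sS=\sS_1\sqcup\dots\sqcup\sS_e$ of totally ordered sets with $n$ elements each, so that $|\sS|=en$. A \emph{subalphabet} is a nonempty subset meeting all the $\sS_j$ in the same number of letters. A \emph{word} $\alpha$ consists of an enumeration of each $\sS_j$. Its \emph{prefix} $\alpha_{\leq i}$ is the subalphabet formed by the first $i$ letters of each enumeration. Words carry the product Bruhat order, in which the increasing word is the smallest.

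A \emph{Bruhat complex} is a complex with the words as a basis, graded by the number of inversions, such that
\begin{itemize}
\item $\partial\alpha$ is a linear combination of words $\beta<\alpha$;
\item if $\beta<\alpha$ arises from $\alpha$ by exchanging two neighbouring letters, then its coefficient in $\partial\alpha$ is nonzero.
\end{itemize}
An order-convex set $\CI$ of words defines a subquotient of each Bruhat complex. Let $h(\CI)$ be the largest total dimension of its homology, over all Bruhat complexes. We use two facts.
\begin{itemize}
\item[(i)] If $\CI$ is stable under exchanging the letters in two fixed neighbouring positions of one enumeration, then $h(\CI)=0$. Indeed, the projection to the cosets of a simple reflection preserves the Bruhat order, so the complex is filtered by acyclic two-term complexes.
\item[(ii)] If $\sS=\sS'\sqcup\sS''$ and $\CI',\CI''$ are convex sets of words in the subalphabets $\sS',\sS''$, then the set of concatenations satisfies
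\[
h(\CI'\CI'')\leq\min\{|\CI''|\,h(\CI'),\ |\CI'|\,h(\CI'')\}.
\]
This follows by filtering along a linear extension of the order on one factor.
\end{itemize}

A \emph{weight} is a function $f:\sS\to\BR$ which is strictly increasing on each $\sS_j$ and has sum zero. Write $f(\sS')$ for its sum over $\sS'$. We call $f$ \emph{generic} if $f(\sS')\neq0$ for every proper subalphabet $\sS'$. If $\beta\leq\alpha$, then
\begin{equation}\label{mono}
f(\beta_{\leq i})\leq f(\alpha_{\leq i}),\quad\text{with equality only if }\beta_{\leq i}=\alpha_{\leq i}.
\end{equation}
In particular,
\[
\CI_f:=\{\alpha\mid f(\alpha_{\leq i})<0\text{ for }1\leq i\leq n-1\}
\]
is a lower set. If $|\sS|\leq2$, it consists of one word.

\begin{lem}\label{lem:generic}
If $f$ is generic and $|\sS|\geq3$, then $h(\CI_f)=0$.
\end{lem}

\begin{proof}
We use induction on $n$. The weights form an open convex cone, which the walls $f(\sS')=0$ cut into chambers. Let $f_0$ lie on exactly one wall, belonging to $\sS=\sS'\sqcup\sS''$, and let $f$ be a nearby weight with $f(\sS')<0$. Then
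\[
\CI_f=\CI_{f_0}\sqcup\CI_{f_0|\sS'}\,\CI_{f_0|\sS''},
\]
and both restrictions of $f_0$ are generic. On the other side of the wall the same holds with $\sS'$ and $\sS''$ exchanged. So if $|\sS'|\geq3$ or $|\sS''|\geq3$, then (ii) and induction show that crossing the wall does not change the homology. Other walls exist only for $(e,n)=(1,3),(1,4),(2,2)$, and in each of these cases there is exactly one. It suffices to find two chambers with $h=0$ that lie on opposite sides of this exceptional wall when it exists.

Let $e=1$. If only the smallest letter has negative weight, then $\CI_f$ consists of the words beginning with that letter. If only the largest letter has positive weight, then $\CI_f$ consists of the words ending with that letter. In both cases $h(\CI_f)=0$ by (i). The exceptional wall is defined by the vanishing of the sum of the weights of the non-extreme letters, so it separates these two chambers.

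Let $e=2$. Take $f$ of sum zero on each $\sS_j$, with nonzero sum on every nonempty proper subset of $\sS_1$, and very small on $\sS_2$. Then membership in $\CI_f$ does not involve the second enumeration, and (i) applies. Exchanging $\sS_1$ and $\sS_2$ gives the second chamber.
\end{proof}

\begin{lem}\label{lem:comb}
For every weight $f$ we have $h(\CI_f)\leq1$.
\end{lem}

\begin{proof}
We use induction on $n$, and may assume $|\sS|\geq3$. Let $s_0$ be the smallest letter of $\sS_1$. For small $t>0$, the weight $f^*:=f+t(|\sS|^{-1}-\mathbf 1_{s_0})$ is generic. A proper subalphabet has $f^*(\sS')<0$ if and only if either $f(\sS')<0$, or $f(\sS')=0$ and $s_0\in\sS'$. Sorting words by their last proper prefix of $f$-weight zero gives
\[
\CI_{f^*}\setminus\CI_f=\bigsqcup_{\sS'}\CI_{(f|\sS')^*}\,\CI_{f|\sS''},
\]
where $\sS'$ runs over the proper subalphabets with $s_0\in\sS'$ and $f(\sS')=0$, and $\sS''$ is the complement. By Lemma \ref{lem:generic}, the homologies of $\CI_f$ and of $\CI_{f^*}\setminus\CI_f$ have the same dimension. By \eqref{mono}, the latter complex is filtered by the size of $\sS'$, and its graded complex is the direct sum of the displayed pieces.

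By (ii) and Lemma \ref{lem:generic}, only the pieces with $|\sS'|\leq2$ contribute. Such an $\sS'$ is $\{s_0,s\}$ with $s\in\sS_e$ and $f(s)=-f(s_0)$, so there is at most one. Its contribution is at most $h(\CI_{f|\sS''})\leq1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:one}}
For a $U(\mathfrak n)$-module $P$ graded by $A$-weights, let $T(P)$ be the image in the coinvariants $(P\otimes\exp(-\psi_0))_{\mathfrak n}$ of the span of the weight vectors with all $\kappa_i>0$. This is an additive functor. If $P=U(\mathfrak n)\otimes P_0$ is free, then $T(P)$ is the part of $P_0$ with all $\kappa_i>0$, because $\mathfrak n$ lowers $\kappa$. So $T$ takes the standard resolution of $M$ to $(\CD,\partial_1)$.

The standard resolution is graded homotopy equivalent to any other graded free resolution. We use the resolution of $M$ by lowest weight Verma modules (\cite{BGG}). Let each $\sS_j$ be a copy of the set of numbers $\mu_i+\frac{n+1}2-i-\frac w2$, and let $f$ be the tautological weight. The Verma modules are indexed by the words, and the generator attached to $\alpha$ has $\kappa_i=-f(\alpha_{\leq i})$. The differentials follow the Bruhat order. If two words differ by exchanging neighbouring letters, the corresponding entry is a nonzero multiple of a power of a simple root vector, and $\psi_0$ is nonzero on every simple root vector. Thus the coinvariants form a Bruhat complex, and $T$ picks out the subcomplex $\CI_f$. The theorem follows from Lemma \ref{lem:comb}. \qed

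\section{Open Orbit Integrals}\label{sec:open}

\subsection{Two symmetric pairs}
From now on we are in one of two cases, with an involution $\theta$ of $G$ and $H:=G^\theta$.
\begin{itemize}
\item[(As)] $\BK=\BC$, $\theta$ is complex conjugation, and $\tau$ is purely imaginary. Put $d:=n(n+1)/2$.
\item[(BF)] $\BK=\BR$, $\theta$ is conjugation by $\diag(1,-1,1,\dots)$, and $\tau=1$. Then $H=H_1\times H_2$, where $H_1$ acts on the odd and $H_2$ on the even coordinates. Write $\det_1,\det_2$ for the two determinants, and put $d:=\lfloor n^2/4\rfloor$.
\end{itemize}
Let $\mathbf e\in\BR^n$ be the last standard column vector, $V$ the $H$-module that it generates, and $p:=\dim V$. Thus $p=n$ in case (As) and $p=\lceil n/2\rceil$ in case (BF). Put $L:=H\cap\GL_{n-1}(\BK)$, $N_H:=N\cap H$, $N_L:=N\cap L$ and $B_H:=B\cap H$. Then $\psi_0$ is trivial on $N_H$, and
\begin{equation}\label{defb}
b:=\dim N_H\bs N=\dim AN_L=\begin{cases}n(n-1)/2&\text{(As)},\\ \lfloor n^2/4\rfloor&\text{(BF)}.\end{cases}
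\end{equation}
Put $\epsilon_0:=\frac12$ in case (BF) with $n$ even, and $\epsilon_0:=0$ otherwise. On $A$ we have
\begin{equation}\label{modular}
\delta_B^{1/2}\delta_{B_H}^{-1}=(x_1x_3x_5\cdots)^{\epsilon_0}.
\end{equation}

Fix a positive integer $g\leq1+\min_i(\mu_i-\mu_{i+1})$. In case (BF), also fix an integer $j$ such that $s_1:=j+\frac w2+\epsilon_0$ satisfies
\begin{equation}\label{s1}
s_1=g\quad(n\text{ odd}),\qquad \tfrac12\leq s_1\leq\tfrac12(1+\mu_p-\mu_{p+1})\quad(n\text{ even}).
\end{equation}
For an integer $m$ with $1\leq m+w\leq g$, define an algebraic character $\nu$ of $H$ and an integer $k\geq0$ by
\[
\begin{array}{lll}
\text{(As)}&\nu:=\det^{-m},&k:=n(m+w-1),\\[2pt]
\text{(BF), $n$ even}\quad&\nu:=\det_1^{-j}\det_2^{j-m},\quad&k:=p(m+w-1),\\[2pt]
\text{(BF), $n$ odd}&\nu:=\det_1^{-j}\det_2^{j-m},&k:=(p-1)(m+w-1)+g-1.
\end{array}
\]
Let $\chi_H:=\det^w$ in case (As), and $\chi_H:=\det_1^{\lfloor w/2\rfloor}\det_2^{\lceil w/2\rceil}$ in case (BF).

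\begin{lem}\label{lem:branch}
There is a nonzero $H_\BC$-homomorphism
\[
\Lambda:\Sym^kV_\BC\otimes\det V_\BC\otimes\nu\to M.
\]
Moreover, $\Hom_{H_\BC}(M,\chi_H)$ is one-dimensional.
\end{lem}

\begin{proof}
By Pieri's rule, $\Sym^k\otimes\det^a$ occurs in the $\GL_p$-module $M_\alpha\otimes M_\beta^\vee$ if and only if
\[
\alpha_1-a\geq\beta_1\geq\alpha_2-a\geq\dots\geq\alpha_p-a\geq\beta_p,\qquad \sum_i(\alpha_i-a-\beta_i)=k,
\]
and then it occurs once. Take $\beta:=(\mu_1-w,\dots,\mu_p-w)$.

In case (As), $M|_H=M_\mu\otimes M_\beta^\vee$, and we take $a=1-m$.

In case (BF), we use the following fact. If $\mu_{q+1}\leq c\leq\mu_q$, then the multiplicity space of the character $\det^c$ of $\GL_q$ in $M_\mu$ is the $\GL_{n-q}$-module
\[
M_{(\mu_1-c,\dots,\mu_q-c,0,\dots,0)}\otimes M_{(\mu_{q+1},\dots,\mu_n)}\qquad(q\leq n-q).
\]
Indeed, after a twist that makes $\mu$ a partition, the skew diagram $\mu/(c^q)$ falls into these two pieces. For $q=n-p$ the second factor is $M_\beta^\vee$. If $n$ is even, apply this to $H_1$ with $c=-j$, and take $a=1+j-m$. If $n$ is odd, apply it to $H_2$ with $c=j-m$, and take $a=1-j$. The bounds on $c$ follow from \eqref{s1} and $1\leq m+w\leq g$.

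In all cases $\alpha_i-a-\beta_i=m+w-1$, except that it is $g-1$ for $i=p$ in case (BF) with $n$ odd. These numbers lie between $0$ and $g-1$, which gives $\Lambda$. The last assertion is the same computation with $k=0$, taking $c=\lfloor w/2\rfloor$ in case (BF).
\end{proof}

Fix a generator $\lambda_H$ of $\Hom_{H_\BC}(M,\chi_H)$. Let $\mathbf x_L$ be the wedge product of the matrix units spanning $\mathfrak n_L$, and put
\[
y_\Lambda:=\Lambda(\mathbf e^k),\qquad z_\Lambda:=\mathbf x_L\otimes y_\Lambda\in C.
\]
The group $L$ acts on $y_\Lambda$ by the character $\det V\otimes\nu$. The algebra $\mathfrak n_L$ is nilpotent, kills $y_\Lambda$, and is killed by $\psi_0$. Hence $z_\Lambda$ is a cycle of degree $b-n+1$ for every $\partial_t$. On $A$, the weight of $\mathbf x_L$ times $\det V$ is $\delta_{B_H}$. So \eqref{modular} gives
\begin{equation}\label{kappa}
\kappa_i(z_\Lambda)=\begin{cases}i(m+w)&\text{(As)},\\ \frac i2(m+w)&\text{(BF), $i$ even},\\ \frac{i-1}2(m+w)+s_1&\text{(BF), $i$ odd}.\end{cases}
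\end{equation}
In particular $z_\Lambda\in\CD$, and summing over $i$ shows that
\begin{equation}\label{exponent}
k+|\kappa(z_\Lambda)|-dm\quad\text{does not depend on }m.
\end{equation}

\begin{thm}\label{thm:open}
The homology of $(\CD,\partial_1)$ is a line, spanned by the class of $z_\Lambda$.
\end{thm}

\subsection{A matrix coefficient}
Let $X_0:=(e\tau)^{-1}\sum_iE_{i,i+1}$, where the $E_{i,i'}$ are the matrix units. Then $\theta X_0=-X_0$.

\begin{lem}\label{lem:KR}
We have $\lambda_H(\exp(X_0)y_\Lambda)\neq0$.
\end{lem}

\begin{proof}
The elements of $A$ with $x_1=\dots=x_{n-1}$ scale $X_0$, and both $\lambda_H$ and $y_\Lambda$ are eigenvectors of $A$. So $\lambda_H(X_0^ly_\Lambda)$ is nonzero for at most one $l$, and we need only find one such $l$.

Let $\mathfrak q$ be the $(-1)$-eigenspace of $\theta$ in $\mathfrak g$, and $\mathcal N$ its nilpotent cone. In case (As) we identify $\mathfrak q$ with $\mathfrak{gl}_n(\BC)$. We use two results of Kostant and Rallis (\cite{KR71}). First, $\Sym(\mathfrak q)$ is spanned by the products $X^lP$ with $X\in\mathcal N$ and $P\in\Sym(\mathfrak q)^{H_\BC}$. Second, the principal nilpotent elements are dense in $\mathcal N$. Here these are the elements with a single Jordan block, since $X_0$ is one.

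By Lemma \ref{lem:branch}, the symmetrization of each invariant $P$ acts on $\lambda_H$ by a scalar. Since $M^\vee=U(\mathfrak g)\lambda_H$, the Poincar\'e-Birkhoff-Witt theorem and induction on the degree show that the functionals $\lambda_H\circ X^l$, $X\in\mathcal N$, span $M^\vee$. Hence for some $l$ the $H_\BC$-semi-invariant polynomial
\[
Q(X,y):=\lambda_H(X^l\Lambda(y^k)),\qquad (X,y)\in\mathfrak q\times V_\BC,
\]
is nonzero at a point where $X$ is principal nilpotent and $y$ is general. If $V_\BC$ contains a cyclic vector of $X$, then $y$ is cyclic. The basis $y,Xy,X^2y,\dots$ then shows that $(X,y)$ is conjugate to $(X_0,\mathbf e)$, and we are done.

Otherwise we are in case (BF) with $n$ even, and $y=Xy'$ for a cyclic vector $y'$ supported on the odd coordinates. Then $(X,y)$ is conjugate to $(X(0,1),\mathbf e)$, where
\[
X(\alpha,\beta):=\alpha E_{1,2}+E_{2,3}+\dots+E_{n-1,n}+\beta E_{n,1}.
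\]
Conjugation by $\diag(t,1,\dots,1)$ gives
\[
Q(X(t\alpha,t^{-1}\beta),\mathbf e)=t^c\,Q(X(\alpha,\beta),\mathbf e),\qquad c:=j+\lfloor w/2\rfloor=\lfloor s_1-\tfrac12\rfloor\geq0.
\]
Thus $Q(X(\alpha,\beta),\mathbf e)=\alpha^cQ_0(\alpha\beta)$ for a polynomial $Q_0$. As this is nonzero at $(0,1)$, we have $Q_0(0)\neq0$. So it is also nonzero at $(1,0)$, and $X(1,0)=X_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:open}}
By Theorem \ref{thm:one}, it suffices to construct a cocycle on $\CD$ that is nonzero on $z_\Lambda$. Let $\vol$ be a nonzero $N$-invariant $b$-form on $Y:=N_H\bs N$. For $c=\mathbf x\otimes y\in C$, define a form on $Y$ by
\[
P_c:=\lambda_H(uy)\,\iota_{\mathbf x}\vol\qquad(u\in N),
\]
where $\mathfrak n$ acts by right translation. The map $y\mapsto\exp(-\psi_0(u))\lambda_H(uy)$ is an $N$-homomorphism from $M\otimes\exp(-\psi_0)$ to $C^\infty(Y)$. Therefore Cartan's formula gives
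\begin{equation}\label{cartan}
\rd\big(\exp(-\psi_0)P_c\big)=\pm\exp(-\psi_0)P_{\partial_1c}.
\end{equation}

Define $\jmath:A\to Y$ by $\jmath(a):=N_H\,a\exp(X_0)a^{-1}$. Then $\psi_0\circ\jmath=\sum_ix_i$. If $c$ has weight $\gamma$, conjugation by $a$ multiplies $P_c$ by
\[
(\chi_H\gamma^{-1}\delta_B\delta_{B_H}^{-1})(a)=x^{\kappa(c)+\kappa^\circ},
\]
where $\kappa^\circ$ does not depend on $c$. By \eqref{modular}, $\kappa^\circ$ has entries in $\{0,\frac12\}$. So $\jmath^*P_c$ is $x^{\kappa(c)+\kappa^\circ}$ times an invariant form on $A$. It follows that
\[
\Theta(c):=\int_A\jmath^*\big(\exp(-\psi_0)P_c\big),\qquad c\in\CD_{b-n+1},
\]
converges absolutely. By \eqref{cartan} and Stokes' theorem, $\Theta$ vanishes on $\partial_1\CD$. Moreover,
\[
\Theta(z_\Lambda)=J\cdot\lambda_H(\exp(X_0)y_\Lambda)\cdot\prod_i\Gamma(\kappa_i(z_\Lambda)+\kappa^\circ_i),
\]
where $J$ is, up to sign, the Jacobian at the identity of the orbit map of $\jmath(1)$ under the conjugation action of $AN_L$ on $Y$.

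This orbit is open. Indeed, suppose that $h\in AN_L$ fixes $\jmath(1)$. Applying the map $u\mapsto\theta(u)^{-1}u$ shows that $h$ commutes with $\exp(2X_0)$. It also fixes $\mathbf e$, which is a cyclic vector of $X_0$, so $h=1$. Now \eqref{defb} gives $J\neq0$, and Lemma \ref{lem:KR} gives $\Theta(z_\Lambda)\neq0$. \qed

\section{Archimedean Period Relations}\label{sec:APR}

\subsection{Whittaker forms}
Let $K$ be $\BR_+^\times\mathrm{U}(n)$ in case (As) and $\BR_+^\times\mathrm{SO}(n)$ in case (BF). Then $G^0/K=NA$, where $G^0$ is the identity component. Let $\CA^\bullet$ be the complex of smooth $M^\vee$-valued forms $\beta$ on $G^0/K$ such that
\[
u^*\beta=\exp(2\pi\ri\psi_0(u))\,u\cdot\beta\qquad(u\in N).
\]
For $c=\mathbf x\otimes y\in C$, let $\beta[c]$ be the restriction to $A$ of $\langle\iota_{\mathbf x}\beta,y\rangle$, where $\mathfrak n$ now acts by left translation. This identifies $\CA^\bullet$ with $\Hom(C,\Omega^\bullet(A))$, and
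\begin{equation}\label{total}
(\rd\beta)[c]=\pm\,\rd(\beta[c])\pm\beta[\partial_{2\pi\ri}c],
\end{equation}
with signs depending only on the degrees. For $0<\epsilon<\frac12$, let $\CA_\epsilon^\bullet$ be the subcomplex of those $\beta$ such that, for every weight vector $c$, the coefficients $f$ of $\beta[c]$ in a basis of invariant forms satisfy
\begin{equation}\label{growth}
|Df(x)|\ll\prod_ix_i^{\kappa_i(c)-\epsilon}(1+x_i)^{-R}
\end{equation}
for all $R>0$ and all invariant differential operators $D$ on $A$. By \eqref{total} and Stokes' theorem,
\begin{equation}\label{mellin}
\CA_\epsilon^\bullet\to\Hom(\CD_{\bullet-n+1},\BC),\qquad\beta\mapsto\Big(c\mapsto\int_A\beta[c]\Big)
\end{equation}
is a map of complexes up to sign, where $\CD$ carries $\partial_{2\pi\ri}$.

Let $\pi$ be an irreducible essentially tempered representation of $G$ with $\oH^\bullet(\mathfrak g,K;\pi\otimes M^\vee)\neq0$, realized in its Whittaker model for $\exp(2\pi\ri\psi_0)$. The lowest degree of this cohomology is $b$, and
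\[
\oH^b(\mathfrak g,K;\pi\otimes M^\vee)=\Hom_K(\wedge^b(\mathfrak g/\mathfrak k),\pi\otimes M^\vee).
\]
This space is a line, except in case (BF) with $n$ even, where it is the sum of the two characters of $\pi_0(G)$ (see \cite{Cl90,BW}). Fix a nonzero eigenvector $\omega$ of $\pi_0(G)$ in it. We view $\omega$ as a closed $M^\vee$-valued form on $G/K$. Its restriction to $G^0/K$ is nonzero.

If $c$ has weight $\gamma$, the coefficients of $\omega[c]$ are $\gamma^{-1}$ times Whittaker functions of $\pi$. The standard estimate for tempered Whittaker functions (\cite[Lemma 2.5.1, Proposition 2.6.1]{BP21}) therefore says that $\omega\in\CA^b_\epsilon$ for every $\epsilon$. Thus \eqref{mellin} gives a linear functional
\[
\ell_\omega:\oH_{b-n+1}(\CD,\partial_{2\pi\ri})\to\BC.
\]

\subsection{The archimedean modular symbol}
Let $\CQ$ be the cone of positive definite real symmetric $p\times p$ matrices $q$. For a row vector $\zeta\in V^*$, put $y:=q\,{}^t\zeta\in V$, and define a closed $p$-form on $\CQ$ with values in $\Sym^kV_\BC$ by
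\begin{equation}\label{varphi}
\varphi_\zeta:=\exp(-2\pi\zeta y)\,(\ri y)^k\,\rd(\ri y_1)\wedge\dots\wedge\rd(\ri y_p).
\end{equation}
Put $K_H:=H\cap\mathrm O(n)$. We pull $\varphi_\zeta$ back to $H/K_H^0$ by $h\mapsto h_V\,{}^th_V$, where $h_V$ is the action of $h$ on $V$, and we fix an $H$-invariant orientation of $H/K^0_H$. Right translation by $K_H$ changes this orientation by a character $o$. On a factor $\GL_a(\BR)$ of $H$, it is given by $\mathrm{sgn}(\det)^{a+1}$.

Let $\varsigma$ be the character of $\pi_0(H)$ such that
\begin{equation}\label{parity}
K_H\text{ acts on }\omega\text{ by }\varsigma\cdot o.
\end{equation}
As $\dim H/K_H^0=b+p$, we may define the archimedean modular symbol
\begin{equation}\label{archMS}
\wp(\Lambda):=\int_{N_H\bs H/K_H^0}\varsigma(h)\,\langle\omega\wedge\Lambda\varphi_{{}^t\mathbf e}\rangle,
\end{equation}
using a fixed invariant volume form on $N_H$.

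\begin{thm}[Archimedean Period Relation]\label{thm:APR}
The integral \eqref{archMS} converges absolutely, also after inserting $|\det h|^s$ with $\Re s\geq0$. There is a linear functional $\ell$ on the line $\oH_\bullet(\CD,\partial_1)$, independent of $m$ and $\Lambda$, such that
\[
\wp(\Lambda)=(-1)^k\,(k+p-1)!\,(2\pi\ri)^{-dm}\,\ell([z_\Lambda]).
\]
It is nonzero if $\ell_\omega$ is nonzero.
\end{thm}

\begin{proof}
By \eqref{parity}, all components of $H/K_H^0$ contribute equally. A point of the identity component is uniquely $ult$, where $u\in N_H$ differs from the identity only in the last column, $l\in N_LA$, and $t>0$ is a scalar. For $\zeta={}^t\mathbf e$ we then have $y=t^2u\mathbf e$. So
\[
\varphi_{{}^t\mathbf e}=\pm\,\ri^{k+p}\exp(-2\pi t^2)\,t^{2(k+p-1)}\,(u\mathbf e)^k\ \rd(t^2)\wedge\rd u,
\]
where $\rd u$ is an invariant form of top degree in $u$. Hence only the component of $\omega$ along $N_LA$ contributes, and it does not depend on $t$. We obtain
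\[
\wp(\Lambda)=c_0\,\frac{\ri^{k+p}(k+p-1)!}{(2\pi)^{k+p}}\int_A\omega[z_\Lambda],
\]
with $c_0\neq0$ independent of $m$ and $\Lambda$. The convergence follows from $z_\Lambda\in\CD$ and $\det a=\prod_ix_i^i$. Let $\ell'$ be the composition of $\ell_\omega$ with \eqref{scale} for $t=2\pi\ri$. The last integral equals $(2\pi\ri)^{-|\kappa(z_\Lambda)|}\ell'([z_\Lambda])$. By \eqref{exponent}, a nonzero constant multiple of $\ell'$ has the required property.
\end{proof}

\section{Non-vanishing Hypothesis at Infinity}\label{sec:NV}

We keep the notation of the last section.

\begin{thm}[Non-vanishing Hypothesis at Infinity]\label{thm:NV}
The functional $\ell_\omega$ is nonzero. Consequently $\wp(\Lambda)\neq0$ for every $m$ with $1\leq m+w\leq g$.
\end{thm}

The second assertion follows from the first by Theorems \ref{thm:open} and \ref{thm:APR}. For the first we need two lemmas.

\begin{lem}\label{lem:poincare}
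The map \eqref{mellin} is a quasi-isomorphism.
\end{lem}

\begin{proof}
Filter both sides by $|\kappa|$, and then by the degree in $C$. This removes the second term of \eqref{total}. It remains to consider the de Rham complex of $A$ with the growth condition \eqref{growth}, for one fixed $c$.

In one variable, the exponent $\kappa_i-\epsilon$ is negative if $\kappa_i\leq0$ and positive if $\kappa_i>0$. In the first case, $f\mapsto-\int_x^\infty f(t)\,\rd t/t$ is inverse to $x\,\rd/\rd x$. In the second case it is inverse to $x\,\rd/\rd x$ on the functions of integral zero. So the one-variable complex is either contractible, or homotopy equivalent through integration to $\BC$ in degree one. These homotopies preserve the estimates in the other variables, so they can be applied in each variable in turn.
\end{proof}

Let $G^1:=\{h\in G^0\mid|\det h|=1\}$. Elements of $\CA^\bullet$ are relative Lie algebra cochains of $G^1$ with values in $C^\infty(N\bs G^1,\exp(2\pi\ri\psi_0))\otimes M^\vee$. The $L^2$ inner product and an admissible inner product on $M^\vee$ (\cite[II.2]{BW}) define a norm and a formal adjoint $\rd^*$. For a basis of weight vectors $c$,
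\begin{equation}\label{norm}
\|\beta\|^2\asymp\sum_c\int_A|\beta[c]|^2x^{-2\kappa(c)}\prod_i\frac{\rd x_i}{x_i}.
\end{equation}

\begin{lem}\label{lem:gap}
There is $c_1>0$ such that $c_1\|\beta\|\leq\|\rd\beta\|+\|\rd^*\beta\|$ for every $L^2$ form $\beta$ of degree $b-1$ whose distributional derivatives $\rd\beta$ and $\rd^*\beta$ are in $L^2$.
\end{lem}

\begin{proof}
The operator $\rd+\rd^*$ is elliptic on $A$ and has bounded principal symbol. By cutting off and mollifying, we may assume that $\beta$ is smooth and compactly supported on $A$. Since $N$ is amenable, $L^2(N\bs G^1,\exp(2\pi\ri\psi_0))$ is a tempered representation. So it suffices to bound the Laplacian from below on the cochains of degree $b-1$ of all irreducible tempered representations.

Each of these is a summand of an induced representation $I(\varrho,\ri\lambda)$, with $\varrho$ a discrete series of a Levi subgroup and $\lambda$ real. Only finitely many $\varrho$ give nonzero cochains of degree $b-1$. By Kuga's lemma the Laplacian acts on them by $c_\varrho+|\lambda|^2$, with $c_\varrho\geq0$. If $c_\varrho=0$, then $I(\varrho,0)\otimes M^\vee$ would have cohomology in degree $b-1$. But tempered representations have no cohomology below degree $b$ (\cite[III.5.1]{BW}). Hence all $c_\varrho>0$.
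\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NV}]
We use a weighted estimate of Agmon type. Suppose that $\ell_\omega=0$, and let $\epsilon$ be small. By Lemma \ref{lem:poincare}, $\omega=\rd\beta$ with $\beta\in\CA_\epsilon^{b-1}$. Put $f:=\prod_ix_i^{2\epsilon}$. Then
\[
\rd_f:=f\circ\rd\circ f^{-1}=\rd+T,\qquad\|T\|\leq c_2\epsilon,
\]
where $T$ is exterior multiplication by $-\rd\log f$ and $c_2$ does not depend on $\epsilon$. By \eqref{growth} and \eqref{norm}, the forms $\omega_1:=f\omega$ and $f\beta$ are in $L^2$. Let $\beta_1$ be the projection of $f\beta$ to the orthogonal complement of the $L^2$ kernel of $\rd_f$. Then $\rd_f\beta_1=\omega_1$ and $\rd_f^*\beta_1=0$ as distributions.

As $\pi|_{G^1}$ is unitary, $\omega$ is harmonic (\cite[II.3.1]{BW}), so $\rd^*\omega=0$. Hence $\rd_f^*\omega_1=2T^*\omega_1$. Integrating by parts, which is justified by cutting off, we get
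\[
\|\omega_1\|^2=\langle\beta_1,\rd_f^*\omega_1\rangle\leq2c_2\epsilon\,\|\beta_1\|\,\|\omega_1\|.
\]
Together with Lemma \ref{lem:gap}, this gives
\[
c_1\|\beta_1\|\leq\|\omega_1\|+2c_2\epsilon\|\beta_1\|\leq4c_2\epsilon\|\beta_1\|.
\]
For $4c_2\epsilon<c_1$ we conclude that $\beta_1=0$. Then $\omega$ vanishes on $G^0/K$, a contradiction.
\end{proof}

\section{Non-archimedean Period Relations}\label{sec:NAPR}

\subsection{The global data}\label{ssec:data}
We return to the notation of the Introduction. The symbols $G,H,N,L,V,\psi_0$ now denote the following $F$-forms of the objects above.
\begin{itemize}
\item[(As)] Fix a CM extension $E=F(\tau)$, $\bar\tau=-\tau$, such that the base change $\Sigma:=\Pi_E$ is cuspidal. Put $G:=\mathrm{Res}_{E/F}\GL_n$ and $H:=\GL_n$, and use $\mathrm{Tr}_{E/F}$ in \eqref{psi0}.
\item[(BF)] Put $G:=\GL_n$, $H:=H_1\times H_2$ and $\Sigma:=\Pi$. In this case we assume Condition \ref{cond}.
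\end{itemize}
Base change commutes with $\Aut(\BC)$, as one sees on Satake parameters. By \cite{AC89}, a quadratic base change of $\Pi$ is cuspidal if the extension ramifies at a finite place where $\Pi$ is unramified.

In case (BF), we fix an integer $j$ and a finite order Hecke character $\chi$ such that
\begin{itemize}
\item \eqref{s1} holds at every $v$;
\item $\oL(j+\epsilon_0,\Pi\otimes\chi)\neq0$;
\item the sign $\varepsilon_v:=\chi_v(-1)(-1)^{j+\lceil n/2\rceil+1}$ occurs in $\oH^b(\mathfrak g,K;\Pi_v\otimes M_{\mu^v}^\vee)$ for every $v$.
\end{itemize}
This is possible. Recall that unitary standard $L$-functions do not vanish for $\Re s\geq1$ (\cite{JS76}). Under (a), take $s_1=g$ and any $\chi$ with the required signs. For even $n$ the sign condition is empty. Under (b), take $\chi=1$, and $s_1=1$ or $s_1=\frac32$ according as $w$ is odd or even. In the remaining case $w$ is even, and we take $s_1=\frac12$ and $\chi$ as in (c).

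Call $(m,\eta)$ \emph{admissible} if $1\leq m+w\leq g$ and, for all $v$, $\eta_v(-1)$ equals $(-1)^{m+n+1}$ in case (As) and $(-1)^{m+n}$ in case (BF). Define an automorphic character of $H(\BA)$ by
\[
\xi:=(\eta|\cdot|^m)\circ\det\quad\text{(As)},\qquad
\xi:=\big((\chi|\cdot|^j)\circ{\det}_1\big)\big((\eta\chi^{-1}|\cdot|^{m-j})\circ{\det}_2\big)\quad\text{(BF)}.
\]
For each $v$, fix $\omega_v$ for $\Sigma_v$ as in Section \ref{sec:APR}, of sign $\varepsilon_v$ in case (BF). For every admissible pair, \eqref{parity} holds with $\varsigma=\xi_v\nu$. Indeed, $\xi_v\nu o$ is trivial in case (As), and in case (BF) it takes the value $\varepsilon_v$ on the reflections in both $H_1$ and $H_2$.

\subsection{Local integrals}
Let $\psi$ be the character of $F\bs\BA$ with $\psi_v(x)=\exp(2\pi\ri x)$ for all $v$. Whittaker models are taken with respect to $\psi\circ\psi_0$, and all Haar measures at finite places give rational volumes to compact open subgroups. For a Whittaker function $W$ of $\Sigma_\p$ and a Schwartz function $\phi$ on $V^*(F_\p)$, put
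\[
\oZ_\p(s,W,\phi,\xi):=\int_{N_H(F_\p)\bs H(F_\p)}W(h)\,\phi({}^t\mathbf e\,h_V)\,\xi(h)\,|\det h|^s\,\rd h.
\]

This converges absolutely for $\Re s\geq0$. Indeed, $\Sigma_\p$ is generic and unitary up to a twist. By the bound of Jacquet and Shalika on its exponents (\cite{JS81}), for $a=\diag(a_1,\dots,a_{n-1},1)$ the function $W(a)$ is supported where all $|x_i|\ll1$, and
\[
|W(a)|\ll\delta_B(a)^{1/2}|\det a|^{ew/2}\prod_i|x_i|^{\epsilon-ei/2}\qquad\text{for some }\epsilon>0.
\]
After the Iwasawa decomposition, the integral over $a$ is bounded by that of $\prod_i|x_i|^{\kappa_i+\epsilon-ei/2}$, with $\kappa_i\geq ei/2$ given by \eqref{kappa}. The integral over the centre is a Tate integral whose character has absolute value $|\cdot|^{k+p+n\Re s}$.

We say that an admissible pair satisfies (R) at $\p$ if $\Pi_\p$ is unramified, $\eta_\p$ is ramified, and in addition $\p$ splits in $E$ in case (As), or $\chi_\p$ is unramified in case (BF).

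\begin{lem}\label{lem:test}
There are $W,\phi$ with $\phi(0)=0$ and $\oZ_\p(0,W,\phi,\xi)\neq0$. If $k>0$, or if $(\mathrm R)$ holds at $\p$, there are also $W,\phi$ with $\int\phi=0$ and $\oZ_\p(0,W,\phi,\xi)\neq0$.
\end{lem}

\begin{proof}
The restrictions of the $W$ to the mirabolic subgroup include all smooth Whittaker functions of compact support modulo $N$. Take one with small support, and let $\phi$ be the characteristic function of a small neighbourhood of ${}^t\mathbf e$. This proves the first assertion.

If the second assertion fails, then $\oZ_\p(0,W,\phi,\xi)=\lambda(W)\int\phi$ for a nonzero
\[
\lambda\in\Hom_{H(F_\p)}(\Sigma_\p,\ \xi^{-1}|\det h_V|).
\]
Comparing absolute values on the centre gives $k=0$, so (R) holds. In case (As), $\lambda$ exhibits $\Pi_\p^\vee$ as a ramified twist of the unramified representation $\Pi_\p$, which is impossible.

In case (BF), $\Pi_\p$ is a quotient of an unramified principal series, and $H(F_\p)$ has finitely many orbits on the flag variety. By Mackey theory, there is a Borel subgroup $B'$ such that $\xi$ is trivial on all compact subgroups of $(H\cap B')(F_\p)$. The group $B'$ contains a $\theta$-stable maximal split torus (\cite{HW93}), whose eigenlines are permuted by the involution $\diag(1,-1,1,\dots)$. Some orbit of lines spans a subspace meeting the $(-1)$-eigenspace in a line. Let a unit $t$ act by multiplication on this subspace and trivially on the other eigenlines. These elements form a compact subgroup of $(H\cap B')(F_\p)$ on which $\xi$ equals $\eta_\p(t)$. This contradicts (R).
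\end{proof}

\subsection{The action of $\Aut(\BC)$}
For $\sigma\in\Aut(\BC)$, define $t_\sigma\in\widehat\BZ^\times$ by $\sigma(\psi(x))=\psi(t_\sigma x)$ for $x\in\BA_f$. The Gauss sum $\CG(\eta)$ is the product, over the ramified places of $\eta$, of the local Gauss sums of $\eta_\p^{-1}$ against $\psi_\p$. We only use that it is nonzero and satisfies
\begin{equation}\label{gauss}
\sigma(\CG(\eta))=\tw\eta(t_\sigma)\,\CG(\tw\eta).
\end{equation}
Put $\mathbf t:=\diag(t_\sigma^n,\dots,t_\sigma^2,t_\sigma)\in H(\BA_f)$, and
\[
\tw W(h):=\sigma(W(\mathbf t^{-1}h)),\qquad\tw\phi(\zeta):=\sigma(\phi(t_\sigma^{-1}\zeta)).
\]
Then $W\mapsto\tw W$ is a $\sigma$-linear isomorphism onto the Whittaker model of $\tw\Sigma_\p$. At almost all places these operations preserve the normalized spherical data. Let $\tw\xi$ be formed with $\tw\eta$ and $\tw\chi$. The next relation is proved in the same way as its analogue in \cite[Section 6]{JLST}.

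\begin{prp}[Non-archimedean Period Relation]\label{prp:NAPR}
We have
\[
\oZ_\p(0,\tw W,\tw\phi,\tw\xi)=\tw\xi(\mathbf t_\p)\,\sigma\big(\oZ_\p(0,W,\phi,\xi)\big).
\]
Moreover, $\tw\xi(\mathbf t)/\tw\eta(t_\sigma)^d$ does not depend on $(m,\eta)$.
\end{prp}

\begin{proof}
The integral is a rational function of $(\mathrm N\p)^{-s}$, regular at $s=0$. Its Laurent coefficients are finite sums. Apply $\sigma$ to them and substitute $h\mapsto\mathbf t_\p^{-1}h$, noting that ${}^t\mathbf e\,\mathbf t_V^{-1}=t_\sigma^{-1}\,{}^t\mathbf e$. This gives the identity for the rational functions, hence at $s=0$. Finally, $\det\mathbf t=t_\sigma^{n(n+1)/2}$ and $\det_2\mathbf t=t_\sigma^{\lfloor n^2/4\rfloor}$.
\end{proof}

\section{Cohomology Groups and Modular Symbols}\label{sec:MS}

\subsection{Eisenstein classes}
We need the rationality of the mirabolic Eisenstein classes. We deduce it from the topological polylogarithm (\cite{N95,BKL}), represented as in \cite{BCG} by the transgression of a Gaussian Thom form. We give the details, since we must also allow a singularity along the zero section.

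Put $V_\infty:=V(F)\otimes_\BQ\BR$, $\CQ_\infty:=\prod_v\CQ$ and $Z:=(\BR_+^\times)^r\subset F_\infty^\times$. Choose a constant volume form $\rd z$ on $V_\infty$ for which lattices in $V(F)$ have rational covolume, and the measure on $V(\BA_f)$ for which $V(F)\bs V(\BA)$ has volume one. For a Schwartz function $\Phi$ on $V(\BA_f)$, put
\[
\phi(\zeta):=\int_{V(\BA_f)}\Phi(x)\psi(\zeta x)\,\rd x.
\]
Then $\sigma\circ\Phi$ corresponds to $\tw\phi$, and $\Phi(0)=0$ if and only if $\int\phi=0$. For $\zeta\in V_\infty^*$, let $\varphi_\zeta$ be the product over $v$ of the forms \eqref{varphi}, with the standard volume form replaced by $\rd z$. It has values in $\bigotimes_v\Sym^kV_{v,\BC}$, on which $\Aut(\BC)$ acts semilinearly, commuting with $\GL_p(F)$.

Choose a torsion-free arithmetic group $\Gamma\subset\mathrm{SL}_p(F)$ and a subgroup $U$ of finite index in the totally positive units, both fixing $\Phi$. Put $Y':=\Gamma Z\bs\CQ_\infty$.

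\begin{prp}\label{prp:Eis}
Assume that $\phi(0)=0$. Assume further that either $\Phi(0)=0$, or $k=0$ and $r\geq2$. Then the fibre integral
\[
\mathrm E_\Phi:=\int_{U\bs Z}\ \sum_{\zeta\in V^*(F)}\phi(\zeta)\varphi_\zeta
\]
is a closed form of moderate growth on $Y'$, and $\sigma[\mathrm E_\Phi]=[\mathrm E_{\sigma\circ\Phi}]$ in Betti cohomology.
\end{prp}

\begin{proof}
Let $\CP_l$ be the dual of the space of polynomials of degree at most $l$ on the $\BQ$-vector space $V(F)$, tensored with $\BC$. The affine group acts on it. For $z\in V_\infty\otimes\BC$, let $[z]\in\CP_l$ be evaluation at $z$. On $\CQ_\infty\times V_\infty$, put $z_\zeta(q,x):=x+\ri q\,{}^t\zeta$ and
\[
\Psi_\zeta:=z_\zeta^*\big(\exp(2\pi\ri\langle\zeta,z\rangle)\,[z]\,\rd z\big),\qquad\Psi:=\int_{V_\infty^*}\Psi_\zeta\,\rd\zeta,
\]
where $\rd\zeta$ is dual to $\rd z$. These forms are closed, because $\Psi_\zeta$ is the pullback of a holomorphic form of top degree. The coefficients of $\Psi$ are polynomials times a Gaussian in $x$. As $q$ is scaled to zero, $\Psi|_{\{q\}\times V_\infty}$ tends to $[0]$ times the Dirac measure at the origin. Poisson summation gives
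\begin{equation}\label{poisson}
\vartheta:=\sum_{\zeta\in V^*(F)}\phi(\zeta)\Psi_\zeta=\sum_{x_0\in V(F)}\Phi(x_0)\,x_0\cdot\Psi,
\end{equation}
where $x_0$ acts by translation on the form and on its coefficients. The projection $\CP_{kr}\to\bigotimes_v\Sym^kV_{v,\BC}$, $[z]\mapsto\otimes_vz_v^k$, commutes with $\Aut(\BC)$ and takes $\Psi_\zeta|_{x=0}$ to $\varphi_\zeta$.

We note one property of the case $l=0$. The generator of the $v$-th factor of $Z$, acting on both $q$ and $x$, moves $z_\zeta$ with velocity $x_v+2\ri q_v\,{}^t\zeta_v$. This is the gradient of $\langle\zeta,z_\zeta\rangle$ in $\zeta_v$. Contract $\Psi$ with this generator and integrate by parts in $\zeta_v$. The new integrand contains the factor $\sum_{a,a'}\rd(q_v)_{aa'}\wedge z_\zeta^*(\iota_a\iota_{a'}\rd z)$, which is zero since $q_v$ is symmetric. As $\Psi$ is also $Z$-invariant,
\begin{equation}\label{basic}
\text{for $l=0$, the form $\Psi$ is pulled back from }Z\bs(\CQ_\infty\times V_\infty).
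\end{equation}
In particular, the term $x_0=0$ of \eqref{poisson} does not contribute to $\mathrm E_\Phi$ when $k=0$. So the two sides of \eqref{poisson} show that the integrand of $\mathrm E_\Phi$ decays rapidly at the two ends of $U\bs Z$, with bounds of moderate growth on $Y'$. Hence $\mathrm E_\Phi$ is closed and of moderate growth.

Let $\mathfrak L\subset V(F)$ be a lattice of periods of $\Phi$ stable under $\Gamma\times U$. Consider the torus bundle
\[
\CT:=\big((\Gamma\times U)\ltimes\mathfrak L\big)\bs\big((\CQ_\infty/\BR^\times_+)\times V_\infty\big),
\]
and let $\CT^\circ$ be the complement of the finitely many torsion sections in the support of $\Phi$. Integrate $\vartheta$ over the scalings of $q$. This converges for large $q$ because $\phi(0)=0$, and for small $q$, on $\CT^\circ$, by \eqref{poisson}. We get a closed form $\pol_\Phi$ of degree $pr-1$ on $\CT^\circ$, compatible with the maps $\CP_{l+1}\to\CP_l$. By Stokes' theorem, its residue at $x_0$ is $\pm\Phi(x_0)[x_0]$, with a universal sign.

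The classes $\sigma[\pol_\Phi]-[\pol_{\sigma\circ\Phi}]$ have residue zero, so they come from $\oH^{pr-1}(\CT,\CP_l)$. The Koszul complex shows that $\oH^i(\mathfrak L,\CP_{l+1})\to\oH^i(\mathfrak L,\CP_l)$ is zero for $i<pr$. By the Leray spectral sequence, $\oH^{pr-1}(\CT,\CP_{l+pr})\to\oH^{pr-1}(\CT,\CP_l)$ is zero as well. Since our classes are compatible in $l$, we conclude that
\begin{equation}\label{polrat}
\sigma[\pol_\Phi]=[\pol_{\sigma\circ\Phi}].
\end{equation}

The base of $\CT$ is $Y'\times T_U$, where $T_U:=U\BR_+^\times\bs Z$ is a compact torus of dimension $r-1$. If $\Phi(0)=0$, restrict \eqref{polrat} to the zero section, project the coefficients, and integrate over $T_U$. This proves the proposition in that case.

Now let $k=0$ and $r\geq2$, and take $l=0$. The normal bundle of the zero section is the pullback of the bundle $\Gamma Z\bs(\CQ_\infty\times V_\infty)$ on $Y'$. So a small tube around the zero section has boundary $\mathbb S\times T_U$, where $\varpi:\mathbb S\to Y'$ is a bundle of spheres of dimension $pr-1$. Inside the tube, \eqref{poisson} gives $\pol_\Phi=\Phi(0)\alpha+\beta$, where $\alpha$ comes from $x_0=0$. By \eqref{basic}, $\alpha$ is the integral of $\Psi$ along the rays of the normal bundle. It is closed and pulled back from $\mathbb S$, and $\beta$ is smooth and closed on the whole tube. As $\dim T_U\geq1$, the integral of $\alpha$ over $T_U$ vanishes. The integral of $\beta$ over $T_U$ restricts to $\mathrm E_\Phi$ on the zero section. Hence
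\[
\Big[\int_{T_U}\pol_\Phi\Big]=\varpi^*[\mathrm E_\Phi]\quad\text{in }\oH^{(p-1)r}(\mathbb S,\BC).
\]
By the Gysin sequence, $\varpi^*$ is injective in this degree. So the claim follows from \eqref{polrat}.
\end{proof}

\subsection{Cuspidal classes}
Put $M:=\bigotimes_vM_{\mu^v}^{\boxtimes e}$ and $\mathcal X_G:=G(F)\bs G(\BA)/K^r$. The cohomology of $\Sigma\otimes M^\vee$ embeds in $\oH_c^\bullet(\mathcal X_G,M^\vee)$, and $\sigma$ carries its image onto the image for $\tw\Sigma$, commuting with $G(\BA_f)\times\pi_0(G(F_\infty))$. See \cite[Th\'eor\`eme 3.19]{Cl90} and \cite[Section 6]{LLS24}. In particular, the signs $\varepsilon_v$ occur for $\tw\Sigma$, and we fix forms $\omega_v$ for $\tw\Sigma$ as well.

For a Whittaker function $W$ of $\Sigma_f$, let $\omega_W$ be the closed, rapidly decreasing form on $\mathcal X_G$ whose Whittaker coefficient is $W\cdot\bigwedge_v\omega_v$. The isotypic component of our signs in degree $rb$ is isomorphic to $\Sigma_f$. By Schur's lemma there is $c_\sigma\in\BC^\times$, independent of $W$, with
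\begin{equation}\label{schur}
\sigma[\omega_W]=c_\sigma\,[\omega_{\tw W}].
\end{equation}

\subsection{The global modular symbol}
For an admissible pair and a finite set $S$ of finite places, define the partial $L$-value
\[
\CL^S(\Pi;m,\eta):=\begin{cases}\oL^S(m,\Pi,\Sym^2\otimes\eta)\,\oL^S(m,\Pi,\wedge^2\otimes\eta\eta_E)&\text{(As)},\\[2pt]
\oL^S(j+\epsilon_0,\Pi\otimes\chi)\,\oL^S(m,\Pi,\wedge^2\otimes\eta)&\text{(BF)}.\end{cases}
\]
For the moment it is understood as the value at $s=0$ of the product obtained by replacing $m$ with $m+s$ in case (As), and $(j,m)$ with $(j+s,m+2s)$ in case (BF). For $\tw\Pi$ we use $\tw\chi$ in place of $\chi$.

\begin{prp}\label{prp:global}
Fix two admissible pairs, and let $S$ be large enough. Then $\CL^S(\Pi;m,\eta)$ is finite for both. Suppose that $r\geq2$, or that each pair satisfies $(\mathrm R)$ at some place. Then for every $\sigma$ there is $c\in\BC^\times$ such that, for both pairs,
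\[
\sigma\left(\frac{\CL^S(\Pi;m,\eta)}{(2\pi\ri)^{dmr}}\right)=c\cdot\tw\eta(t_\sigma)^d\cdot\frac{\CL^S(\tw\Pi;m,\tw\eta)}{(2\pi\ri)^{dmr}}.
\]
\end{prp}

\begin{proof}
Let $(m,\eta)$ be either pair. Choose $\Lambda=\otimes_v\Lambda_v$ by Lemma \ref{lem:branch}. By Lemma \ref{lem:test}, we can choose $W=\otimes W_\p$ and $\phi=\otimes\phi_\p$, normalized spherical outside $S$, such that $\phi(0)=0$ and all $\oZ_\p(0,W_\p,\phi_\p,\xi)\neq0$. If $k>0$ or (R) holds, we also arrange $\int\phi=0$, using a second place of $S$. Define
\[
\wp(s):=\int_{H(F)\bs H(\BA)/(K_H^0)^r}\xi(h)\,\nu(h_\infty)\,|\det h|^s\sum_{\zeta\in V^*(F)}\phi(\zeta h_{f,V})\,\langle\omega_W\wedge\Lambda\varphi_\zeta\rangle.
\]
The integrand is $H(F)$-invariant by the equivariance of $\Lambda$. The form $\omega_W$ decreases rapidly modulo the centre. Along the centre the integrand decreases rapidly by \eqref{poisson}: either $\Phi(0)=0$, or $k=0$ and the term $x_0=0$ drops out by \eqref{basic}. So $\wp(s)$ is entire.

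This is the global integral of Flicker (\cite{F88}) or of Bump and Friedberg (\cite{BF90}). For large $\Re s$ it unfolds to an integral over $N_H(\BA)\bs H(\BA)$. The unfolding uses only that $\xi$ is trivial on $H(F)$ and on unipotent elements. By the unramified computations in these papers, the places outside $S$ contribute the shifted product defining $\CL^S$. The remaining local integrals converge for $\Re s\geq0$. Hence
\begin{equation}\label{euler}
\wp(0)=c_S\cdot\CL^S(\Pi;m,\eta)\cdot\prod_v\wp(\Lambda_v)\cdot\prod_{\p\in S}\oZ_\p(0,W_\p,\phi_\p,\xi),
\end{equation}
where $c_S\neq0$ depends only on the measures and orientations. All the local factors are nonzero, by Theorem \ref{thm:NV} and our choices. So $\CL^S(\Pi;m,\eta)$ is finite.

Now make the additional assumption, so that Proposition \ref{prp:Eis} applies. Let $\tw\wp$ be the symbol formed with $\tw W$, $\tw\phi$, $\tw\xi$ and $\sigma\Lambda\sigma^{-1}$. At a small enough level, the domain of $\wp(0)$ is a finite union of connected quotients, indexed by elements $h_i\in H(\BA_f)$. The function $\phi(\,\cdot\,h_{i,V})$ corresponds to a rational multiple of $\Phi(h_{i,V}^{-1}\,\cdot\,)$. On each component, pass to a finite cover whose arithmetic group is the product of a group $U$ of central units and a group acting on $V$ with determinant one. Then integrate over $U\bs Z$. This writes $\wp(0)$ as a linear combination, with coefficients in $\BQ\cdot\xi(h_i)$, of integrals of restrictions of $\omega_W$ against forms $\Lambda\mathrm E_{\Phi_i}$. The pairing of a closed rapidly decreasing form with a closed form of moderate growth computes the Poincar\'e pairing (\cite[Section 5]{Bo81}). So \eqref{schur} and Proposition \ref{prp:Eis} give
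\begin{equation}\label{equiv}
\sigma(\wp(0))=c_\sigma\cdot\tw\wp(0).
\end{equation}

Since $N$, $\psi_0$, $\mathbf x_L$ and the diagonal torus of $H$ are defined over $F$, $\sigma$ induces a $\sigma$-linear isomorphism from the complex $(\CD,\partial_1)$ of $\Pi$ at $v$ to that of $\tw\Pi$ at $\sigma\circ v$. It takes $z_{\Lambda_v}$ to $z_{\sigma\Lambda_v\sigma^{-1}}$. The homology is a line, and two nonzero $\sigma$-linear functionals on a line are proportional. Therefore Theorem \ref{thm:APR} gives
\[
\sigma\big((2\pi\ri)^{dm}\wp(\Lambda_v)\big)=c_v\,(2\pi\ri)^{dm}\,\wp(\sigma\Lambda_v\sigma^{-1}),
\]
with $c_v\in\BC^\times$ independent of $(m,\eta)$. Insert \eqref{euler} into both sides of \eqref{equiv}, and use this relation and Proposition \ref{prp:NAPR}. The proposition follows.
\end{proof}

\section{Symmetric Square Periods and the Blasius-Deligne Conjecture}\label{sec:end}

\subsection{The periods}
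Let $\rho$ be $\Sym^2$ or $\wedge^2$. The function $\oL^S(s,\Pi,\rho\otimes\eta)$ has no zero at an integer $m$ with $m+w\geq1$. For $m+w=1$ this is a theorem of Shahidi (\cite{Sh97}). For $m+w\geq2$ the Euler product converges absolutely by the bounds of \cite{LRS}. So the first assertion of Proposition \ref{prp:global} in case (As) shows that both factors of $\CL^S$ are finite and nonzero. This covers $\Sym^2$ at all critical pairs of sign $+$, and $\wedge^2$ at all pairs satisfying the admissibility conditions of case (BF).

The omitted Euler factors have no pole at these points, nor does the standard factor at $j+\epsilon_0$, again by \cite{JS81}. The local Langlands correspondence commutes with $\sigma$ up to an unramified quadratic twist (\cite[Section 7]{H01}), and this twist disappears on applying $\rho$. Hence the Euler factors of $\rho\otimes\eta$ at $m$ are $\Aut(\BC)$-equivariant.

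If $(m,\eta)$ has sign $-$, then $(1-m,\eta^{-1})$ has sign $+$ for $\Pi^\vee$. Shahidi's functional equation (\cite{Sh90}) holds with the Artin local factors (\cite{She24}). It reads
\begin{equation}\label{FE}
\oL(m,\Pi,\Sym^2\otimes\eta)=c_F\prod_\p\varepsilon_\p(m)\prod_v\gamma_v(m)\cdot\oL(1-m,\Pi^\vee,\Sym^2\otimes\eta^{-1}).
\end{equation}
Here the $\varepsilon_\p$ are taken for rational Haar measures, and $c_F\neq0$ depends only on $F$ and $n$. By Remark \ref{rem:crit} and the values of the gamma function at integers and half-integers,
\begin{equation}\label{gammav}
\gamma_v(m)=(2\pi\ri)^{m(d_++d_-)+a}\cdot q(\mu^v,m),\qquad q(\mu^v,m)\in\BQ^\times,
\end{equation}
where $a\in\BZ$ depends only on $n$ and $w$. Thus all critical values are finite and nonzero.

\begin{dfn}[Symmetric Square Periods]\label{def:period}
Let $\eta_0$ be trivial if $w+n$ is even, and the quadratic character of $F(\sqrt{-1})/F$ otherwise. Put $m_+:=1-w$ and $m_-:=-w$, so that $(m_\pm,\eta_0)$ is critical of sign $\pm$. Define
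\[
\Omega_\pm(\Pi):=\frac{\oL(m_\pm,\Pi,\Sym^2\otimes\eta_0)}{(2\pi\ri)^{m_\pm rd_\pm}\,\CG(\eta_0)^{d_\pm}}\in\BC^\times.
\]
\end{dfn}

Fix $\sigma\in\Aut(\BC)$. For a critical pair of sign $\pm$, put
\[
\mathsf a(m,\eta):=\frac{\sigma\big((2\pi\ri)^{-mrd_\pm}\oL(m,\Pi,\Sym^2\otimes\eta)\big)}{\tw\eta(t_\sigma)^{d_\pm}\,(2\pi\ri)^{-mrd_\pm}\oL(m,\tw\Pi,\Sym^2\otimes\tw\eta)}\in\BC^\times.
\]
For a pair with $1\leq m+w\leq g$ and all $\eta_v(-1)=(-1)^{m+n}$, define $\mathsf b(m,\eta)$ by the same formula, with $\wedge^2$ in place of $\Sym^2$ and with the exponent $d_-$. When $m+w\geq1$, these numbers do not change if finitely many Euler factors are removed. By \eqref{gauss}, the identity \eqref{reci} says exactly that $\mathsf a(m,\eta)$ depends only on the sign of $(m,\eta)$.

\begin{lem}\label{lem:dual}
As $(m,\eta)$ runs over the critical pairs of sign $-$, the number $\mathsf a(m,\eta)$ for $\Pi$ is a constant multiple of the number $\mathsf a(1-m,\eta^{-1})$ for $\Pi^\vee$.
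\end{lem}

\begin{proof}
For a Weil-Deligne representation $\varrho$ and a rational Haar measure we have
\[
\sigma(\varepsilon(\varrho,\psi_\p))=\varepsilon(\tw\varrho,\sigma\circ\psi_\p)=(\det\tw\varrho)(t_{\sigma,\p})\,\varepsilon(\tw\varrho,\psi_\p)
\]
(see \cite[Section 3]{T79}). So $\sigma$ takes $\prod_\p\varepsilon_\p(m)$ to the corresponding product for $(\tw\Pi,\tw\eta)$, times $\tw\eta(t_\sigma)^{d_++d_-}$ and a factor independent of $(m,\eta)$. The product of the numbers $q(\mu^v,m)$ is the same for $\Pi$ and $\tw\Pi$. Now use \eqref{FE}, \eqref{gammav} and the identity $m(d_++d_-)+(1-m)d_+=md_-+d_+$.
\end{proof}

\begin{lem}\label{lem:asai}
Let $E/F$ be a CM extension with $\Pi_E$ cuspidal. Then the product $\mathsf a(m,\eta)\,\mathsf b(m,\eta\eta_E)$ is the same for all critical pairs of sign $+$. Condition \ref{cond} is not needed.
\end{lem}

\begin{proof}
Fix two pairs $(m,\eta)$ and $(m',\eta')$. If $r\geq2$, or if both satisfy (R), the claim is Proposition \ref{prp:global} in case (As).

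Let $F=\BQ$. Choose a prime that splits in $E$ and at which $\Pi,\eta,\eta'$ are unramified. Let $F'$ be a real quadratic field ramified at this prime, with character $\eta_{F'}$. Then $(m,\eta\eta_{F'})$ and $(m',\eta'\eta_{F'})$ satisfy (R), so the claim holds for them. The representation $\Pi_{EF'}$ is cuspidal, so the claim also holds over $F'$, for the base changes of the two given pairs. Up to a sign independent of the pair, the product attached to the base change of $(m,\eta)$ equals the product attached to $(m,\eta)$ times that attached to $(m,\eta\eta_{F'})$. Dividing gives the lemma.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Condition \ref{cond} passes to $\Pi^\vee$. By Lemma \ref{lem:dual}, it suffices to compare two critical pairs $(m,\eta)$ and $(m',\eta')$ of sign $+$. Choose $j$ and $\chi$ as in Section \ref{ssec:data}. Let $E/F$ be a CM extension ramified at a finite place where $\Pi,\chi,\eta,\eta'$ are unramified. Then $\Pi_E$ is cuspidal. The pairs $(m,\eta\eta_E)$ and $(m',\eta'\eta_E)$ are admissible for (BF) and satisfy (R).

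Apply Proposition \ref{prp:global} in case (BF) to these two pairs. The standard $L$-value of $\Pi$ that occurs is nonzero and the same for both. The identity then shows that the one of $\tw\Pi$ is nonzero too. Hence $\mathsf b(m,\eta\eta_E)=\mathsf b(m',\eta'\eta_E)$. By Lemma \ref{lem:asai}, $\mathsf a(m,\eta)=\mathsf a(m',\eta')$, which proves \eqref{reci}. The last assertion follows by letting $\sigma$ run over $\Aut(\BC/\BQ(\Pi,\eta))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
First let $\eta_1$ be quadratic. We claim that $\mathsf a(m,\eta)^2=\mathsf a(m,\eta\eta_1)^2$. By Lemma \ref{lem:dual}, we may assume that the sign is $+$. Choose a CM extension $E$ ramified at a finite place where $\Pi$ and $\eta_1$ are unramified, and define a second CM extension $E'$ by $\eta_{E'}=\eta_E\eta_1$. Both base changes of $\Pi$ are cuspidal. Lemma \ref{lem:asai} for $E$ and for $E'$ gives
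\begin{align*}
\mathsf a(m,\eta)\,\mathsf b(m,\eta\eta_E)&=\mathsf a(m,\eta\eta_1)\,\mathsf b(m,\eta\eta_{E'}),\\
\mathsf a(m,\eta)\,\mathsf b(m,\eta\eta_{E'})&=\mathsf a(m,\eta\eta_1)\,\mathsf b(m,\eta\eta_E).
\end{align*}
Multiplying these proves the claim. Thus $\sigma(R)=\pm R$ for all $\sigma\in\Aut(\BC/\BQ(\Pi,\eta))$, and $R^2\in\BQ(\Pi,\eta)^\times$.

Now let $\eta_1$ have order $2^a$ with $a\geq2$, and use induction on $a$. The field $F'$ cut out by $\eta_1^2$ is totally real, and $\eta_1$ becomes quadratic over $F'$. The case just proved, applied to $\Pi_{F'}$, shows that
\[
\prod_{i=1}^{2^{a-1}}\frac{\oL(m,\Pi,\Sym^2\otimes\eta\eta_1^{2i+1})}{\oL(m,\Pi,\Sym^2\otimes\eta\eta_1^{2i})}
\]
is algebraic. The induction hypothesis applies to the characters $\eta_1^{2i}$, with each of the pairs $(m,\eta)$ and $(m,\eta\eta_1)$. It shows that every factor is a nonzero algebraic multiple of $R$. Hence $R$ is algebraic.
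\end{proof}

\end{document}
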